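# Derivation of the Four-Wave Kinetic Equation with a Self-Consistent Resonance Condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $2\leftrightarrow2$ Hamiltonian in action-angle variables, with a nonlinear frequency shift that may be of order one. The couplings have prescribed modulus and quenched random sign. Taking the large box limit and then $\epsilon\to0$, we prove that the spectrum obeys a Wave Kinetic equation whose $\delta$-function retains the shift, so that the resonant manifold moves with the solution. The result holds on the whole lifespan of the smooth kinetic solution, with error $O(\epsilon)$, and in every dimension under a dispersion condition. The initial angles are arbitrary, and the initial actions need only moment bounds and a smooth weak limit. If the angles are random, typical modes remain independent on the same time scale $1/\epsilon^2$. The proof uses the random signs and does not cover constant couplings.

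## I. Introduction

Onorato and Dematteis [1] obtained the four-wave Wave Kinetic (WK) equation from a formal expansion of the actions and angles in the coupling $\epsilon$. Their calculation suggests that only the initial angles need to be random. It justifies the equation at the initial time only, and it checks the persistence of the statistics up to times $1/\epsilon$. It also requires the nonlinear frequency shift to be removed from the resonance condition.

There are two main routes to positive kinetic times. The first keeps the couplings fixed and controls a diagrammatic expansion. Lukkarinen and Spohn [2] treated equilibrium correlations. Deng and Hani derived the WK equation and propagation of chaos for the Nonlinear Schrödinger equation in $d\ge3$ [3], and then reached the full kinetic lifespan [4]. Their data are a smooth profile times i.i.d. variables. For the one-dimensional $\beta$-FPUT chain, Ref. [5] reaches the power $2/3$ of the kinetic time.

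The second route, due to Kraichnan [6], randomizes the Hamiltonian. It leads formally to closed equations with memory [7], from which the WK equation is recovered by inserting free propagators [8]. The rigorous results of this kind known to us [9,10] stop short of the kinetic time.

In all the rigorous derivations we know, the linear dispersion relation fixes the resonant manifold. However, there is numerical evidence that the effective resonances are those of the renormalized frequencies [11].

We follow the second route and prove a kinetic limit in which the resonance condition depends on the evolving spectrum. We allow general dispersion relations, dimensions one and two, and deterministic, rough initial data. The WK equation depends only on the moduli of the couplings. Our theorem therefore says that it describes almost all Hamiltonians with given moduli.

The memory equations below are Kraichnan's, with a mean-field term added. Related equations were proved for Langevin spin glasses in [12]. Our non-backtracking expansion adapts the method of [13], and the splitting in Lemma 3 goes back to [14].

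## II. The Hamiltonian model

Wave numbers belong to $\Lambda^*=L^{-1}\mathbb Z^d/\mathbb Z^d\subset\mathbb T=\mathbb R^d/\mathbb Z^d$, and $N=L^d$. This covers lattice systems and, after rescaling, continuous systems with a frequency cutoff. We use the following notation.

- A *quartet* is $q=\{\{k_1,k_2\},\{k_3,k_4\}\}$, with four distinct wave numbers and $k_1+k_2=k_3+k_4$. Primed sums run over ordered tuples forming a quartet.
- $y_i=y(k_i)$ and $\Delta y=y_1+y_2-y_3-y_4$.
- $\int_{234}$ is the integral over $k_1+k_2=k_3+k_4$ at fixed $k_1$.
- $\|x\|_p^p=N^{-1}\sum_k|x_k|^p$, and $|f|_m$ is the $C^m$ norm.
- A vector $x$ is identified with the measure $N^{-1}\sum_kx_k\delta_k$, and $\rightharpoonup$ is weak convergence as $L\to\infty$.

The Hamiltonian is
$$
\mathcal H=\sum_k\omega_kI_k+\frac1{2N}\sum_{k,k'}(V+\epsilon W)_{kk'}I_kI_{k'}+\frac{\epsilon}{2N}\sum_{1234}{}'g_qT_{1234}\sqrt{I_1I_2I_3I_4}\,\cos\Delta\theta .\tag{1}
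$$
The functions $\omega,V,W,T$ are real and smooth, $V$ and $W$ are symmetric, and $T$ has the symmetries of a quartet. The $g_q$ are independent fair signs, constant in time. The symbols $\mathbb P$ and $\mathbb E$ refer to these signs.

For $V=0$, $W_{kk'}=2T_{kk'kk'}$ and $g\equiv1$, Eq. (1) is the Hamiltonian of [1] written for action densities, apart from the terms with $k_1=k_2$ or $k_3=k_4$.

Set $\Omega^\epsilon_k[\mu]=\omega_k+\int(V+\epsilon W)_{kk'}\,d\mu(k')$ and $\Omega=\Omega^0$. With $a_k=\sqrt{I_k}e^{-i\theta_k}$, the dynamics is
$$
i\dot a=\Omega^\epsilon[|a|^2]\,a+\epsilon F(a),\qquad F_1(a)=\frac1N\sum_{234}{}'g_qT_{1234}\,a_2^*a_3a_4 .\tag{2}
$$
It conserves $\|a\|_2$. The initial data do not depend on the signs, and satisfy
$$
\sup_L\|I^{\rm in}\|_p<\infty\ \text{ for all }p<\infty,\qquad I^{\rm in}\rightharpoonup n^{\rm in}\in C^\infty(\mathbb T).\tag{3}
$$
In particular $\max_kI_k^{\rm in}\le N^{o(1)}$.

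The renormalized WK equation is
$$
\partial_\tau n_1=4\pi\int_{234}T_{1234}^2\,(n_2n_3n_4+n_1n_3n_4-n_1n_2n_3-n_1n_2n_4)\,\delta\big(\Delta\Omega[n(\tau)]\big),\qquad n(0)=n^{\rm in}.\tag{4}
$$
Here $2\pi\delta(x)=\int e^{isx}ds$, with the $s$-integral taken last. We write the right-hand side as $\eta[n]-\Gamma[n]n$, where $\eta$ is the term containing $n_2n_3n_4$.

Let $M=\int n^{\rm in}$. We assume that one of the following conditions holds for all $\Omega=\Omega[\mu]$ with $\mu\ge0$ of mass $M$.

**(A1)** $d\ge1$, and the four group velocities $\nabla\Omega(k_i)$ are pairwise distinct on $\operatorname{supp}T$.

**(A2)** $d\ge3$, $\operatorname{supp}T\subset B^4$ for an open ball $B$ of radius less than $1/4$, and the Hessian of $\Omega$ is positive definite on $\overline B$.

**Theorem 1.** *Equation (4) has a unique smooth solution on a maximal interval $[0,\tau_{\max})$. For each $\tau_*<\tau_{\max}$ there are $K,\epsilon_0>0$ such that, for $0<\epsilon<\epsilon_0$, all data satisfying (3) and all continuous $\phi$,*
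$$
\lim_{L\to\infty}\mathbb P\Big(\sup_{0\le t\le\tau_*/\epsilon^2}\Big|\frac1N\sum_k\phi(k)I_k(t)-\int\phi\,n(\epsilon^2t)\Big|>K\epsilon\int|\phi|\Big)=0 .
$$

*Remarks*

- For $V=0$, Eq. (4) is the standard WK equation. The shift $\epsilon W$ affects only the error.
- When $V=0$, condition (A1) admits $\omega=|k|^\alpha$ with $\alpha\ne0,1$, if $T$ is cut off near $k=0$ and near coinciding wave numbers. Condition (A2) needs no cutoff at coinciding wave numbers.
- The shift can be arbitrarily strong. Take $d\ge3$, $\lambda>0$ and $V=\lambda h\otimes h$ with $h\ge0$, where $\omega=|k|^2$ and $h=|k|^4$ on $B$. Then $\Omega[n]=|k|^2+\lambda(\int hn)|k|^4$ satisfies (A2). If $1/n^{\rm in}=1+h$, then at $\tau=0$
$$\frac{d}{d\tau}\int hn=\pi\int\!dk_1\!\int_{234}T^2(\Delta h)^2n_1n_2n_3n_4\,\delta(\Delta\Omega).$$
This is positive if $T\Delta h\ne0$ at some resonant quartet, and the resonant manifold then moves.
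- We obtain no rate in $L$, and the theorem says nothing about the particular choice $g\equiv1$.

## III. The tree expansion

Until the end of Sec. V A, $\epsilon$ is fixed. Constants $K$ may depend on it, but not on $L$ or on the order $j$ of the expansion.

Let $\mathcal K(f,f',f'')(k_1)=2\int_{234}T^2f_2^*f_3'f_4''$. We look for a response function $R_k(t,s)$, $s\le t$, and a covariance $C_k(t,s)$. At equal time arguments put
$$
S=2\mathcal K(C,R,C)-\mathcal K(R,C,C),\qquad D=\mathcal K(C,C,C),
$$
and set $\Omega^\epsilon(t)=\Omega^\epsilon[C(t,t)]$. The memory equations are
$$
\partial_tR(t,s)=-i\Omega^\epsilon(t)R(t,s)-\epsilon^2\int_s^tS(t,u)R(u,s)\,du,\qquad R(s,s)=1,\tag{5}
$$
$$
C(t,s)=R(t,0)R(s,0)^*n^{\rm in}+\epsilon^2\int_0^t\!\!\int_0^sR(t,u)D(u,u')R(s,u')^*\,du'\,du .\tag{6}
$$
This is a polynomial Volterra system in the algebra $C^m(\mathbb T)$. Update $R$ by the integrated form of (5), and then $C$ by (6). This map is a contraction on any sufficiently short extension of the time interval. By the Schur product theorem, it preserves positive semidefiniteness of each kernel $C_k$. Hence there is a unique solution, with $C_k$ positive semidefinite, as long as the $C^m$ norms stay bounded. Let $[0,t_*]$ be an interval of existence.

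Keep $R$ fixed. Define $C^0=R(t,0)R(s,0)^*n^{\rm in}$ and $D^j=\mathcal K(C^j,C^j,C^j)$, and define $C^{j+1}$ by (6) with $D^j$ in place of $D$. The Schur product theorem gives $0\le C^j\le C$ as kernels. Thus the $C^j$ are uniformly bounded, and
$$|(C-C^{j+1})(t,s)|_0\le K\int_0^t\!\!\int_0^s|(C-C^j)(u,u')|_0\,du'\,du .$$
Therefore $C^j\to C$ uniformly.

We build approximate solutions of (2), starting from $b^0_k=b^0_{k\setminus q}=R_k(t,0)a_k^{\rm in}$:
$$
\xi_1^j=\frac1N\sum_{234}{}'g_qT\,(b^j_{2\setminus q})^*\,b^j_{3\setminus q}\,b^j_{4\setminus q},\qquad b_k^{j+1}(t)=b_k^0(t)-i\epsilon\int_0^tR_k(t,s)\xi_k^j(s)\,ds .\tag{7}
$$
The quantity $b^{j+1}_{k\setminus q}$ is defined like $b^{j+1}_k$, with the two terms of $\xi^j_k$ that carry the quartet $q$ omitted. By (5), for $j\ge1$,
$$
\partial_tb^j=-i\Omega^\epsilon(t)b^j-i\epsilon\xi^{j-1}-\epsilon^2\int_0^tS(t,s)b^j(s)\,ds,\qquad b^j(0)=a^{\rm in}.\tag{8}
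$$

Iterating (7) expresses $\xi^j_k$, $b_k^j-b_k^0$, $b^j_{k\setminus q}-b_k^0$ and their conjugates as finite sums of *tree sums*
$$
X=N^{-\nu}\sum_{\text{labelings}}w\prod_{\text{vertices}}g_q,\qquad|w|\le N^{o(1)} .
$$
The tree is ternary with $\nu\ge1$ vertices, and the weight $w$ is deterministic. A labeling assigns wave numbers to the edges, with $k$ on the root edge. The four edges at each vertex form a quartet, which must differ from the quartet of the parent vertex.

## IV. Averaging over the signs

We write $A\approx A'$ if every $L^p(\mathbb P)$ norm of $A-A'$, $p<\infty$, is at most $N^{-1+o(1)}$. The bound must be uniform in wave numbers and times, at fixed $j$.

**Lemma 1.** *Tree sums $X_1,\dots,X_r$ satisfy $|\mathbb E\prod X_i|\le N^{o(1)}$ and*
$$\mathbb E\prod X_i\approx\sum_{\rm pairings}\ \prod_{\{i,l\}}\mathbb EX_iX_l .$$
*Moreover, $\mathbb EX_1X_2\approx0$ unless the two trees have the same root wave number and the same depth.*

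*Proof.* Let $\nu$ be the total number of vertices. Only *even* labelings contribute, namely those in which every quartet occurs an even number of times. They contain at most $\nu/2$ distinct quartets.

Fix the pattern of coincidences among the quartets, and label the vertices from the roots outwards. A vertex whose quartet has already occurred leaves at most two choices. A new quartet leaves at most $N^2$ choices. It leaves only $O(N)$ if one of its three outgoing wave numbers is a root label or has been met before.

There are thus $O(N^\nu)$ even labelings. All but $O(N^{\nu-1})$ of them are *regular*, in the following sense. Each quartet occurs exactly twice, and the graph joining each quartet to its four wave numbers is a forest with exactly one root label in each component.

In a regular labeling, the path from a root to a vertex maps to a non-backtracking path in this forest, hence to the unique geodesic. Two vertices of one tree therefore have different quartets. Two vertices with the same quartet lie at the same depth, in trees with the same root label and the same top quartet. Since that top quartet occurs only twice, the trees split into pairs, and the two trees of a pair carry the same quartets.

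Conversely, a labeling that is regular on each pair of a pairing is even. Apart from $O(N^{\nu-1})$ exceptions it is regular, with that pairing. This proves all the claims. ∎

In particular, moments factorize over distinct wave numbers, up to $\approx$. Also, for $j\ge1$,
$$
b^j_1-b^j_{1\setminus q}=-\frac{2i\epsilon}Ng_qT\int_0^tR_1(t,s)\big[(b^{j-1}_{2\setminus q})^*b^{j-1}_{3\setminus q}b^{j-1}_{4\setminus q}\big](s)\,ds\approx0 .\tag{9}
$$

**Second moments.** Let $P_k^j(t,s)=\mathbb E\,b_k^j(t)b_k^j(s)^*$. Let $\mathcal K_L$ denote $\mathcal K$ with $\int_{234}$ replaced by $N^{-2}\sum'_{234}$. In a regular labeling of $\xi\xi^*$ the two top quartets coincide. Using (9) and factorization, we get
$$
\mathbb E\,\xi^j(t)\xi^j(s)^*\approx\mathcal K_L(P^j,P^j,P^j)(t,s).\tag{10}
$$
Hence, up to $\approx$, the $P^j$ obey the recursion defining the $C^j$, with $I^{\rm in}$ and $\mathcal K_L$ in place of $n^{\rm in}$ and $\mathcal K$.

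Test (10) against a continuous function of $k_1$. The result is the integral of a continuous function of the independent variables $(k_2,k_3,k_4)$ against a product of three measures. By induction, $P^j\rightharpoonup C^j$ and $\mathbb E\xi^j\xi^{j*}\rightharpoonup D^j$, with masses bounded uniformly in time. This is why weak convergence suffices in (3).

The difference $b^j-b^{j-1}$ consists of the trees of depth exactly $j$, and $\xi^j-\xi^{j-1}$ of those of depth $j+1$. By Lemma 1,
$$
\mathbb E\|b^j-b^{j-1}\|_2^2\to\int(C^j-C^{j-1})(t,t),\qquad\mathbb E\|\xi^j-\xi^{j-1}\|_2^2\to\int(D^j-D^{j-1})(t,t).\tag{11}
$$
For continuous $\phi$ and $j'\le j$, we also have
$$
\frac1N\sum_k\phi(k)\,b_k^j(t)b_k^{j'}(s)^*\to\int\phi\,C^{j'}(t,s)\quad\text{in every }L^p(\mathbb P).\tag{12}
$$
Indeed, the mean converges, the variance is at most $N^{-1+o(1)}$ by factorization, and all higher moments are at most $N^{o(1)}$.

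**A bound uniform in $j$.** Put $\sigma^j_k(t)=P^j_k(t,t)^{1/2}$. Equation (10) and Young's convolution inequality give
$$\|(\mathbb E|\xi^j|^2)^{1/2}\|_6\le K\|\sigma^j\|_2^2\|\sigma^j\|_6+o(1).$$
Moreover $\|\sigma^j\|_2^2\to\int C^j(t,t)\le K$. By (7) and Minkowski's inequality, $y_j(t)=\limsup_L\|\sigma^j(t)\|_6$ satisfies $y_{j+1}\le K+K\int_0^ty_j$. Hence $y_j\le Ke^{Kt}$. Lemma 1 bounds $\mathbb E|b_k^j|^6$ by $K(\sigma_k^j)^6+o(1)$, so
$$
\limsup_{L\to\infty}\mathbb E\int_0^{t_*}\|b^j\|_6^6\,dt\le K .\tag{13}
$$

**Lemma 2.** *The residual $\rho^j=\partial_tb^j+i\Omega^\epsilon[|b^j|^2]b^j+i\epsilon F(b^j)$ satisfies*
$$\lim_{j\to\infty}\limsup_{L\to\infty}\mathbb E\int_0^{t_*}\|\rho^j\|_2\,dt=0 .$$

*Proof.* In $F_1(b^j)-\xi_1^j$, expand in the three differences (9) at $k_2,k_3,k_4$. By Hölder's inequality, the terms with two or more differences are at most $N^{-1}N^2N^{-2+o(1)}$. In the terms with one difference, $g_q^2=1$, and all exclusions of $q$ can be removed at the same cost.

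Put $\hat C_k(t,s)=b_k^j(t)b_k^{j-1}(s)^*$. The difference at $k_3$ contributes
$$-2i\epsilon N^{-2}\sum{}'T^2\int_0^t\hat C_2^*R_3\hat C_4\,b_1^{j-1}(s)\,ds ,$$
and the difference at $k_4$ contributes the same amount. The conjugated difference at $k_2$ contributes
$$+2i\epsilon N^{-2}\sum{}'T^2\int_0^tR_2^*\hat C_3\hat C_4\,b_1^{j-1}(s)\,ds .$$
Therefore
$$
F(b^j)\approx\xi^j-i\epsilon\int_0^t\hat S(t,s)b^{j-1}(s)\,ds,\qquad\hat S=2\mathcal K_L(\hat C,R,\hat C)-\mathcal K_L(R,\hat C,\hat C).
$$
Together with (8), this gives
$$
\rho^j\approx i\big(\Omega^\epsilon[|b^j|^2]-\Omega^\epsilon(t)\big)b^j+i\epsilon(\xi^j-\xi^{j-1})+\epsilon^2\int_0^t\big(\hat Sb^{j-1}-Sb^j\big)ds .
$$
Approximate the continuous kernels $T^2R$ and $V+\epsilon W$ uniformly by sums of products, and apply (12). We find that $\hat S$ converges to $S$ with $C$ replaced by $C^{j-1}$, and that $\Omega^\epsilon[|b^j|^2]$ converges to $\Omega^\epsilon[C^j(t,t)]$. Both limits hold in $L^2(\mathbb P)$ for the supremum over $k$. The claim follows from (11), dominated convergence in time, and $C^j\to C$. ∎

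## V. The thermodynamic limit: the renormalized wave kinetic equation

### A. Control of the remainder

Define $G(x,y,z,w)=N^{-2}\sum'_{1234}g_qT\,x_1^*y_2^*z_3w_4$.

**Lemma 3.** *With probability $1-O(1/N)$, all vectors satisfy*
$$|G(x,y,z,w)|\le K\|x\|_6\|y\|_2\|z\|_2\|w\|_2 .$$
*By symmetry, the norm $\|\cdot\|_6$ may be placed on any argument.*

*Proof.* Let $\kappa=\|x\|_\infty\|y\|_2\|z\|_2\|w\|_2$. For fixed vectors, $G=\sum_qg_qc_q$ with $\sum|c_q|^2\le K\kappa^2/N$. Hoeffding's inequality gives $\mathbb P(|G|>\lambda\kappa)\le4e^{-\lambda^2N/K}$.

Restrict each vector to $\nu$ modes. There are at most $(eN/\nu)^{4\nu}$ choices of supports. Each unit ball has a $1/8$-net with at most $17^{2\nu}$ points, and the supremum of $|G|$ is at most twice its maximum over the nets. Take $\lambda^2=K(\nu/N)\log(eN/\nu)$ with $K$ large, and sum over $\nu$. Outside an event of probability $O(1/N)$,
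$$
|G|\le K\sqrt{\alpha\log(e/\alpha)}\;\kappa\tag{14}
$$
whenever each vector has at most $\alpha N$ nonzero entries, $0<\alpha\le1$. By symmetry, the supremum norm in $\kappa$ may be placed on any argument.

Now let $\|x\|_6=\|y\|_2=\|z\|_2=\|w\|_2=1$. The part of $x$ with $|x_k|\le1$ is handled by (14) with $\alpha=1$. For $l\ge1$, the part with $2^{l-1}<|x_k|\le2^l$ has at most $64\cdot2^{-6l}N$ entries, and its $\ell^2$ norm is at most $8\cdot2^{-2l}$.

Split $y,z,w$ at height $2^{3l/2}$. A term containing a low part is at most $K2^{3l/2}2^{-2l}$, by (14) with $\alpha=1$ and the supremum norm on that part. The three high parts have at most $2^{-3l}N$ entries each, so the remaining term is at most $K2^l2^{-3l/2}\sqrt l$. Both bounds are summable in $l$. ∎

**Proposition 1.** *As $L\to\infty$ and then $j\to\infty$, $\sup_{t\le t_*}\|a-b^j\|_2\to0$ in probability. Moreover, in probability,*
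$$
\sup_{t\le t_*}\Big|\frac1N\sum_k\phi(k)I_k(t)-\int\phi\,C(t,t)\Big|\to0\qquad(L\to\infty).\tag{15}
$$

*Proof.* Write $b=b^j$ and $w=a-b$, and differentiate $\|w\|_2^2/2$.

The term $\Omega^\epsilon[|a|^2]w$ contributes nothing, because the frequency is real. The difference of the two frequencies contributes at most $K(\|a\|_2+\|b\|_2)\|b\|_2\|w\|_2^2$.

The nonlinearity contributes $\epsilon\operatorname{Im}[G(w,a,a,a)-G(w,b,b,b)]$. Substitute $a=b+w$. The term $G(w,w,w,w)$ is real and drops out. Every other term contains at least one $b$ and at least two $w$'s, so Lemma 3 applies with the $\ell^6$ norm on $b$. Since $\|w\|_2\le K+\|b\|_6$, we obtain
$$
\frac d{dt}\|w\|_2\le K(1+\|b\|_6^2)\|w\|_2+\|\rho^j\|_2,\qquad w(0)=0 .
$$
By (13), the Gronwall factor is bounded in probability, uniformly in $j$, for large $L$. Lemma 2 then gives the first claim.

By (8), $\mathbb E\int_0^{t_*}\|\partial_tb^j\|_2^2\,dt$ is bounded in $L$. Hence (12) at $s=t$, $j'=j$ holds uniformly in $t$, in probability. Letting $j\to\infty$ proves (15). ∎

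### B. The weakly nonlinear limit

In this subsection all constants are independent of $\epsilon$, and $\langle s\rangle=1+|s|$. Let $\mathcal O$ be the set of functions $\Omega[\mu]+\int W\,d\mu'$, where $\mu\ge0$ has mass within $\delta_0$ of $M$ and $\mu'$ has total variation at most $\delta_0$. This set is convex and bounded in every $C^m$. By compactness, for small $\delta_0$ it satisfies (A1) or (A2) with uniform constants.

For $\Omega\in\mathcal O$ and $A$ supported in $\operatorname{supp}T$, define
$$
J_s[A]=\int_{234}e^{is\Delta\Omega}A,\qquad\mathcal K_s^\Omega(f,f',f'')=2J_s[T^2f_2^*f_3'f_4''] .
$$

**Lemma 4.** *Let $m_0=d+3$. The following bounds hold uniformly in $\Omega\in\mathcal O$.*

(a) $|J_s[A]|_0\lesssim\langle s\rangle^{-3}|A|_{m_0}$.

(b) $|J_s[A\,f(k_i)]|_0\lesssim\langle s\rangle^{-3/2}|A|_{m_0}|f|_0$ *for* $i=2,3,4$.

(c) *For $m\ge2m_0+2$,*
$$|\mathcal K_s^\Omega(f,f',f'')|_m\lesssim\langle s\rangle^{-3/2}\big(|f|_m|f'|_{m-1}|f''|_{m-1}+\text{permutations}\big).$$

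*Proof.* Freeze $k_1$ and $k_i$, and integrate over the remaining free wave number. The gradient of the phase is the difference of the other two group velocities. Under (A1), three integrations by parts give (a) and (b).

Under (A2), put $u=k_3-k_1=k_2-k_4$. Let $H_{il}$ be the Hessian of $\Omega$ averaged over the segment $[k_i,k_l]$.

If $k_3$ is frozen, the gradient is $H_{24}u$ and all derivatives of the phase are $O(|u|)$. Integration by parts gives $\langle s|u|\rangle^{-d-1}$, whose integral over $u$ is $O(\langle s\rangle^{-d})$. This proves (a), and (b) for $i=3$ and, by symmetry, for $i=4$.

If $k_2$ is frozen, the gradient is bounded below by a multiple of $|k_3-(k_1+k_2)/2|$. Cut out a ball of radius $|s|^{-1/2}$ around $(k_1+k_2)/2$ and integrate by parts outside it. This gives $\langle s\rangle^{-d/2}$.

For (c), we differentiate in $k_1$ without differentiating the phase. Given a direction $e$, let $Y$ be the vector field that moves $k_1,k_3$ by $e$ and $k_2,k_4$ by $e'$, where
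$$
e'=-\frac{e\cdot(\nabla\Omega_1-\nabla\Omega_3)}{|\nabla\Omega_2-\nabla\Omega_4|^2}(\nabla\Omega_2-\nabla\Omega_4)\ \text{ under (A1)},\qquad e'=H_{24}^{-1}H_{13}e\ \text{ under (A2)}.
$$
In both cases $Y$ is smooth near $\operatorname{supp}T$ and $Y\Delta\Omega=0$. In the coordinates $(k_1,u,k_2)$, the divergence theorem gives
$$e\cdot\nabla J_s[A]=J_s[YA+(\operatorname{div}_{k_2}e')A].$$
Apply this identity up to $m$ times, and use (b) on the most differentiated of $f,f',f''$. The other two then need at most $m/2+m_0\le m-1$ derivatives. ∎

Differentiating along a segment in $\mathcal O$ and using (a), we also get
$$
|(\mathcal K_s^\Omega-\mathcal K_s^{\Omega'})(f,f',f'')|_0\lesssim\langle s\rangle^{-2}|\Omega-\Omega'|_{m_0}|f|_{m_0}|f'|_{m_0}|f''|_{m_0}.\tag{16}
$$

Fix $m=2m_0+2$. With $\Omega=\Omega[n]$, set
$$
\gamma[n]=\int_0^\infty\big[2\mathcal K^\Omega_s(n,1,n)-\mathcal K^\Omega_s(1,n,n)\big]ds .
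$$
Then $\Gamma=2\operatorname{Re}\gamma$ and $\eta[n]=2\operatorname{Re}\int_0^\infty\mathcal K^\Omega_s(n,n,n)\,ds\ge0$. Consider nonnegative functions with mass within $\delta_0$ of $M$. By (b) and (16), $\gamma$ and $\eta$ are Lipschitz for $|\cdot|_0$ on $C^m$-bounded sets of such functions.

To solve (4), iterate $\partial_\tau n^{l+1}=\eta[n^l]-\Gamma[n^l]n^{l+1}$. On a short interval, the iterates are nonnegative, keep their mass within $\delta_0$ of $M$, and stay in a ball of $C^m$ by (c). They contract in $|\cdot|_0$. Since (c) is linear in the top norm, all higher norms stay bounded on the same interval. The limit conserves $M$ by the symmetry of the integrand, so it can be continued as long as $|n|_m$ is bounded. Uniqueness follows from the Lipschitz bound. This proves the first statement of Theorem 1.

**Proposition 2.** *For small $\epsilon$, Eqs. (5) and (6) have a solution up to $t_*=\tau_*/\epsilon^2$. Uniformly in $k$ and $t\le t_*$,*
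$$
C(t,t)=n(\epsilon^2t)+O(\epsilon),\qquad|R(t,0)|^2=\exp\Big(-\int_0^{\epsilon^2t}\Gamma[n(\tau)]\,d\tau\Big)+O(\epsilon).
$$

*Proof.* Let $r,c,\tilde S,\tilde D$ be $R,C,S,D$ multiplied by $\exp(i\int_s^t\Omega^\epsilon(u)\,du)$, and put $n^\epsilon(t)=c(t,t)$. Then
$$\tilde S=2\mathcal K_{t-s}^{\Omega}(c,r,c)-\mathcal K^{\Omega}_{t-s}(r,c,c),\qquad\tilde D=\mathcal K^{\Omega}_{t-s}(c,c,c),$$
where $\Omega$ is the time average of $\Omega^\epsilon$ between $s$ and $t$. The equations become
$$
\begin{aligned}
\partial_tr(t,s)&=-\epsilon^2\int_s^t\tilde S(t,u)r(u,s)\,du,\\
\partial_tc(t,s)&=-\epsilon^2\int_0^t\tilde S(t,u)c(u,s)\,du+\epsilon^2\int_0^s\tilde D(t,u)r(s,u)^*du .
\end{aligned}\tag{17}
$$
The second equation holds for either order of $t$ and $s$, and $\dot n^\epsilon=2\operatorname{Re}\partial_tc|_{s=t}$.

For $s\le t$, define $r^0(t,s)=\exp(-\int_{\epsilon^2s}^{\epsilon^2t}\gamma[n(\tau)]d\tau)$ and $c^0(t,s)=r^0(t,s)n(\epsilon^2s)$. Let $B_0$ exceed their $C^{m-1}$ norms by $1$, uniformly in $\epsilon$. We work on the largest interval in $[0,t_*]$ on which the solution exists and
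$$
|r|_{m-1}\le B_0,\qquad|c|_{m-1}\le B_0,\qquad\Big|\int n^\epsilon-M\Big|\le\delta_0 .\tag{18}
$$
For small $\epsilon$, the averaged frequencies then lie in the convex set $\mathcal O$.

*Regularity.* Let $X(t)$ be the supremum of $|r|_m+|c|_m$ up to time $t$. By Lemma 4, the kernels $\tilde S(t,u)$ and $\tilde D(t,u)$ are $O(\langle t-u\rangle^{-3/2})$ in $C^0$ and $O(\langle t-u\rangle^{-3/2}X)$ in $C^m$. Use the product estimate $|ff'|_m\lesssim|f|_m|f'|_0+|f|_0|f'|_m$ in (17). It gives $X(t)\lesssim1+\epsilon^2\int_0^tX$. Hence $X\lesssim1$ and $|\partial_tr|_m+|\partial_tc|_m\lesssim\epsilon^2$.

*Loss of memory.* In (17), put $v=t-u$ and make two sets of replacements.

1. Replace $r(t,u)$ by $1$, $c(t,u)$ by $n^\epsilon(t)$, $r(u,s)$ by $r(t,s)$, and $c(u,s)$ by $c(t,s)$. By (b), the integrands change by $O(\epsilon^2\langle v\rangle^{-1/2})$.
2. Replace the averaged frequency by $\Omega[n^\epsilon(t)]$. By (16), the integrands change by $O(\langle v\rangle^{-2}(\epsilon+\epsilon^2v))$.

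Both errors integrate to $O(\epsilon)$ over $0\le v\le t_*$. Extending the integrals to $v=\infty$ costs $O(\langle t-s\rangle^{-1/2})$ in the first equation and $O(\langle t\rangle^{-1/2})$ in the second. For $s<t$, the $\tilde D$ term is itself $O(\langle t-s\rangle^{-1/2})$.

Thus, in $C^0$, for $f=r$ or $f=c$ and $s\le t$,
$$
\begin{aligned}
\epsilon^{-2}\dot n^\epsilon&=\eta[n^\epsilon]-\Gamma[n^\epsilon]n^\epsilon+O(\epsilon+\langle t\rangle^{-1/2}),\\
\epsilon^{-2}\partial_tf(t,s)&=-\gamma[n^\epsilon(t)]f(t,s)+O(\epsilon+\langle t-s\rangle^{-1/2}).
\end{aligned}
$$
After multiplication by $\epsilon^2$, the errors have time integral $O(\epsilon)$. The Lipschitz bounds and Gronwall's inequality give first $|n^\epsilon(t)-n(\epsilon^2t)|_0\lesssim\epsilon$, and then $|r-r^0|_0+|c-c^0|_0\lesssim\epsilon$.

*Continuation.* Interpolating with the $C^m$ bound, we get $|r-r^0|_{m-1}+|c-c^0|_{m-1}\lesssim\epsilon^{1/m}$. For small $\epsilon$, all inequalities in (18) are therefore strict. Since $X$ is bounded, the solution and the estimates extend to $t_*$. ∎

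Theorem 1 follows from (15) and Proposition 2.

## VI. Persistence of the initial statistics

Now let the initial angles be independent and uniform, and keep the actions deterministic. Brackets $\langle\cdot\rangle$ denote the average over these angles at fixed signs. They also average over auxiliary independent standard circular Gaussians $\zeta_k$.

Call a sequence of vectors $u$ *null* if
$$\max_{x\in\mathbb Z^d}\Big|\frac1N\sum_ku_ke^{2\pi ik\cdot x}\Big|\to0\qquad(L\to\infty).$$

**Theorem 2.** *Fix $\epsilon<\epsilon_0$ and $t\le\tau_*/\epsilon^2$. There are deterministic numbers $v_k\ge0$, depending on $L$, with the following property. Put $Z_k=R_k(t,0)a_k^{\rm in}+\sqrt{v_k}\,\zeta_k$. For every $p$ and every bounded Lipschitz $f:\mathbb C^p\to\mathbb R$,*
$$
\frac1{N^p}\sum_{k_1,\dots,k_p}\mathbb E\,\big|\langle f(a_{k_1}(t),\dots,a_{k_p}(t))\rangle-\langle f(Z_{k_1},\dots,Z_{k_p})\rangle\big|\to0 .
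$$
*Moreover $v\rightharpoonup v^\infty:=C(t,t)-|R(t,0)|^2n^{\rm in}$. If $I^{\rm in}-n^{\rm in}$ is null, then $\|v-v^\infty\|_1\to0$.*

*Proof.* We use two facts about a null vector $u$ whose moments are bounded as in (3). First, its product with a continuous function is null, by trigonometric approximation. Second, $\mathcal K_L$ tends to zero uniformly in $k$ if one argument is $u$ and the other two have bounded moments. To see this, expand $T^2$ in its absolutely convergent Fourier series, and use Parseval's identity for the other two arguments. The moment bounds needed below follow from the recursion (10) and Hölder's inequality.

Take two solutions $a,a'$ with the same signs and actions and with independent angles. Let $b^j,b'^j$ be their expansions. By Hoeffding's inequality and the Borel–Cantelli lemma, the initial products $a^2$, $a'^2$, $aa'$ and $aa'^*$ are almost surely null. Condition on such angles.

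The derivation of (10) applies unchanged to $\mathbb E\,b^jb^j$, $\mathbb E\,b'^jb'^j$, $\mathbb E\,b^jb'^j$ and $\mathbb E\,b^jb'^{j*}$. Each is a null initial product times two response factors, plus a double time integral of $\mathcal K_L$ evaluated on the previous iterate. By induction on $j$, this integral tends to zero uniformly in $k$.

Lemma 1 and the method of moments now apply. Uniformly over distinct $k_1,\dots,k_p$, the $2p$ variables $b^j_{k_i}-b^0_{k_i}$ and $b'^j_{k_i}-b'^0_{k_i}$ are asymptotically independent circular Gaussians. Their variances are $v_k^j\approx P_k^j(t,t)-|R_k(t,0)|^2I_k^{\rm in}$. By (10), these are bounded, and they do not depend on the angles up to $\approx$.

Define $v_k=\langle\mathbb E|a_k(t)-b_k^0(t)|^2\rangle$. Proposition 1 holds for every sequence of angles, hence uniformly in the angles. By (12) and conservation of $\|a\|_2$, the convergence of $\|a-b^j\|_2$ also holds in $L^2(\mathbb P)$. Thus $\|v-v^j\|_1\to0$ as $L\to\infty$ and then $j\to\infty$. On average over the tuples, we may therefore replace $b^j$ by $a$ and $v^j$ by $v$.

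Let $A=\langle f(a)\rangle$ and $z=\langle f(Z)\rangle$. We have shown that $\mathbb EA-z$ and $\mathbb EA^2-z^2=\langle\mathbb Ef(a)f(a')\rangle-z^2$ tend to zero in absolute value, on average over the tuples. Hence so does $\mathbb E(A-z)^2$.

The weak limit of $v$ follows from $P^j\rightharpoonup C^j$. If $I^{\rm in}-n^{\rm in}$ is null, the same induction shows that $P^j-C^j$ is null and that $\mathcal K_L(P^j,P^j,P^j)\to D^j$ uniformly in $k$. This gives the last claim. ∎

### A. The actions

The $Z_k$ are independent. For almost all sign patterns, in the sense of Theorem 2, typical actions therefore remain independent at every kinetic time. This requires no assumption on the initial actions beyond (3).

If $I^{\rm in}-n^{\rm in}$ is null, Proposition 2 identifies the mean $\langle|Z_k|^2\rangle$ for typical $k$. Up to $O(\epsilon)$, it is the solution of
$$
\frac{dI}{d\tau}=\eta_k[n(\tau)]-\Gamma_k[n(\tau)]\,I,\qquad I(0)=I_k^{\rm in}.\tag{19}
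$$
The amplitude $|Z_k|$ has the Rice law that corresponds to the one-mode equation of [15]. Independent random actions with mean $n^{\rm in}(k)$ and bounded moments satisfy (3) and the null condition almost surely.

Equation (19) can fail without the null condition. For even $L$, put $I_k^{\rm in}=2n^{\rm in}(k)$ when the first coordinate of $Lk$ is even, and $I_k^{\rm in}=0$ otherwise. Momentum conservation keeps the odd modes empty forever, which contradicts (19) wherever $\eta>0$. Theorem 1 still applies to these data. Randomness of the amplitudes thus matters for the law of a single mode, but not for the spectrum.

### B. Angles

Each $Z_k$ is rotation invariant. The angles of typical nonempty modes are therefore uniform, mutually independent and independent of the actions. For the Hamiltonian (1), this extends the persistence argued in [1] from times of order $1/\epsilon$ to the whole kinetic lifespan.
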